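\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[font=footnotesize]{caption}
\usepackage{amsmath,amssymb,amsthm,booktabs,tikz}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{cook}{Cook's Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\bin}{\operatorname{bin}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Adr}{\mathsf{Adr}}
\newcommand{\Cnt}{\mathsf{Cnt}}
\newcommand{\Req}{\mathsf{Req}}
\newcommand{\Ans}{\mathsf{Ans}}

\begin{document}

\title{Unconditional Hardness of Dyck Selection with Kleene Star,\\ and Nondeterminism in Two-Way Pushdown Automata}
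\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fine-grained lower bounds for regular expression matching rest on unproved hypotheses, and several hypotheses of this kind were refuted in 2026. Nogami, Nakamura and Terauchi traced the hardness of matching with intersection, squaring and complement to \emph{Dyck Selection}, which asks whether one string can be picked from each of several sets so that the concatenation is balanced. We add one Kleene star to this problem and prove lower bounds that need no hypothesis. They hold for all deterministic word-RAM algorithms.
\begin{itemize}
\item Deciding whether a regular expression of length $N$ with a single Kleene star matches a balanced string over two pairs of parentheses takes $N^{2-o(1)}$ time. So does Dyck reachability, the basic case of CFL reachability, on graphs with $N$ edges.
\item Some language accepted by a two-way nondeterministic pushdown automaton is accepted by no deterministic one. This answers a question about the model that has been open since the 1970s. More generally, $k$ nondeterministic heads cannot be simulated by $2k-1$ deterministic heads.
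\item Deciding simulation between two finite automata takes $N^{2-o(1)}$ time, and deciding whether $k$ tree automata accept a common tree takes $N^{k-o(1)}$ time. Both bounds match the textbook algorithms.
\end{itemize}
The proofs compress $T$ steps of a RAM into an instance of size $T^{1/2+o(1)}$ and then diagonalize. Online routing turns random access into Horn rules on a hypercube with $T^{1+o(1)}$ points, and Behrend's sphere construction lets a context-free grammar simulate intersection. The lower bounds for the matching problems themselves remain conditional.
\end{abstract}

\section{Introduction}

A regular expression of length $m$ can be matched against a string of length $n$ in $O(nm)$ time. With intersection or complement, the classical bound becomes $O(n^3m)$, or $O(n^\omega m)$ with fast matrix multiplication. A line of work in fine-grained complexity argues that such bounds cannot be improved by much~\cite{BI16,ABV18,NNT26,KU26}. For intersection, squaring and complement, Nogami, Nakamura and Terauchi~\cite{NNT26} located the difficulty in one problem, \emph{Dyck Selection (DS)}. In its simplest form, DS asks whether a product $S_1S_2\cdots S_n$ of finite sets of strings over two pairs of parentheses contains a balanced string. They reduced $k$-Clique to DS, Orthogonal Vectors to a variant of DS, and these problems in turn to matching.

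All of these lower bounds are conditional, and the conditions have turned out to be fragile. The Exponential Time Hypothesis, and with it SETH, was refuted in October 2026~\cite{Ope26,Cla26}. The 3SUM, APSP and Hyperclique hypotheses have also fallen~\cite{AV26,Fis26,ALPPW26}, and a refutation of the $k$-Clique Hypothesis has been announced (see the references of~\cite{JMN26}). The Orthogonal Vectors Conjecture is still open as far as we know, but it can no longer be justified by SETH.

We therefore ask: \emph{can the quadratic hardness of selecting a balanced string be proved outright?} We show that it can, once a set may be selected from repeatedly. In \emph{Iterated Dyck Selection (IDS)}, we are given strings $u,v$ and a finite set $S$ of strings, and ask whether $uS^*v$ contains a balanced string.

IDS is a classical problem under a new name. Up to logarithmic factors in the input size, it is the same as emptiness of pushdown automata, as Dyck reachability in sparse graphs, and as recognition of the hardest language of two-way nondeterministic pushdown automata~\cite{Ryt81,CMS22}. It has been solvable in cubic time since 1968~\cite{AHU68}, and it is the source of the ``cubic bottleneck'' of program analysis~\cite{HM97}. Many conditional lower bounds are known for it~\cite{ABV18,CCP18,KD23}. To our knowledge, no superlinear bound on a RAM was known unconditionally.

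\subsection{Our Results}

Throughout, an algorithm is a deterministic word-RAM algorithm, and $N$ is the input size. None of the following theorems has an unproved assumption.

\subsubsection{Hardness of Iterated Dyck Selection}

\begin{theorem}\label{thm:ids}
There is a constant $C$ such that no algorithm solves either of the following problems in $O\bigl(N^2/2^{C\sqrt{\log N}}\bigr)$ time:
\begin{enumerate}
\item[\textup{(a)}] Iterated Dyck Selection;
\item[\textup{(b)}] Dyck reachability with two pairs of parentheses, on graphs with $N$ edges.
\end{enumerate}
In particular, neither can be solved in $O(N^{2-\varepsilon})$ time for any constant $\varepsilon>0$.
\end{theorem}

Part (a) concerns regular expressions of the form $u(s_1+\cdots+s_k)^*v$. Part (b) concerns a single pair of vertices, so the bound is not explained by the size of the output. The theorem passes to every problem to which Dyck reachability reduces in near-linear time, including pushdown emptiness and CFL reachability in general.

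\subsubsection{Nondeterminism in Two-Way Pushdown Automata}

Two-way pushdown automata were introduced in 1967~\cite{GHI67}. We write 2NPDA and 2DPDA for the nondeterministic and deterministic versions. Whether they accept the same languages is one of the oldest questions about the model; see~\cite{AHU68,Gal77}. The analogous question for counter machines was settled by Chrobak~\cite{Chr84}, but to our knowledge the pushdown case has remained open. Cook~\cite{Coo72} proved that every 2DPDA language can be recognized in linear time on a RAM. Since a 2NPDA can solve IDS, Theorem~\ref{thm:ids} separates the two classes.

\begin{theorem}\label{thm:pda}
\begin{enumerate}
\item[\textup{(a)}] Some language is accepted by a one-head 2NPDA but by no one-head 2DPDA.
\item[\textup{(b)}] For every $k\ge1$, some language accepted by a $k$-head 2NPDA cannot be decided in $O(N^{2k-\varepsilon})$ time for any $\varepsilon>0$. It is accepted by no 2DPDA with $2k-1$ heads.
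\end{enumerate}
\end{theorem}

Balasubramanian, Chistikov and Majumdar~\cite{BCM26} use the conjectured hardness of $k$-head 2NPDA languages as a hypothesis. The upper bound for these languages has exponent $3k$, and part (b) proves a lower bound with exponent $2k$.

\subsubsection{Hardness of Simulation and Intersection}

For some problems, the method determines the exponent exactly.

\begin{theorem}\label{thm:tight}
Fix a constant $\varepsilon>0$.
\begin{enumerate}
\item[\textup{(a)}] No algorithm decides in $O(N^{2-\varepsilon})$ time whether one finite automaton simulates another.
\item[\textup{(b)}] For $k\ge2$, no algorithm decides in $O(N^{k-\varepsilon})$ time whether $k$ deterministic top-down tree automata accept a common tree.
\item[\textup{(c)}] For $k\ge1$, no algorithm decides in $O(N^{2k-\varepsilon})$ time whether a context-free grammar generates a string accepted by each of $k$ given DFAs.
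\end{enumerate}
\end{theorem}

Simulation can be decided in $O(N^2)$ time~\cite{HHK95}, and the product construction solves the problem in (b) in $O(N^k)$ time. So (a) and (b) are tight. Table~\ref{tab:sum} collects the bounds.

\begin{remark}
The closest earlier results derive polynomial lower bounds from the time hierarchy for families of problems with a parameter $k$. Examples are pebble games~\cite{AIK84,Ber12} and, by Swernofsky and Wehar~\cite{SW15}, the problems in Theorem~\ref{thm:tight}(b) and (c). These results give exponents $\Omega(k)$ with a loss in the constant, and they say nothing for the smallest values of $k$. Theorems~\ref{thm:ids} and~\ref{thm:pda}(a) correspond to $k=1$.
\end{remark}

\begin{remark}
We do not prove an unconditional bound for DS without the star, or for the matching problems of~\cite{NNT26}. In the dynamic program for matching with complement, every chain of dependencies has length $O(n+m)$, whereas our reduction creates chains of length $N^{2-o(1)}$. Our bounds also do not cover randomized algorithms, and the exponent of IDS is only located between $2$ and $3$.
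\end{remark}

\begin{table}[t]
\centering
\caption{Upper bounds and unconditional lower bounds. A lower bound entry is a running time that no deterministic algorithm achieves.}\label{tab:sum}
\begin{tabular}{llll}
\toprule
Problem & Upper bound & Lower bound & Notes\\
\midrule
IDS, Dyck reachability & $O(N^3)$ & $N^2/2^{C\sqrt{\log N}}$ & Thm~\ref{thm:ids}\\
A fixed $k$-head 2NPDA language & $O(N^{3k})$ & $N^{2k-\varepsilon}$ & Thm~\ref{thm:pda}\\
Simulation & $O(N^2)$ & $N^{2-\varepsilon}$ & Thm~\ref{thm:tight}, tight\\
Intersection of $k$ tree automata & $O(N^k)$ & $N^{k-\varepsilon}$ & Thm~\ref{thm:tight}, tight\\
Intersection of a grammar and $k$ DFAs & $O(N^{3k+1})$ & $N^{2k-\varepsilon}$ & Thm~\ref{thm:tight}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Technical Overview}

Our only source of hardness is diagonalization. Suppose that a RAM computation with a short description and $T$ steps can be turned into an IDS instance of size $T^{1/2+o(1)}$. Then a subquadratic algorithm for IDS predicts the outcome of every such computation faster than the computation runs, which is impossible. The classical route through alternation and auxiliary pushdown machines~\cite{CKS81,Coo71} is far too wasteful for this. It verifies claims of the form ``at time $t$, cell $a$ holds $b$'', of which there are about $T^2$, and it spends a control state on each claim. We take a square root of this cost twice. Either step alone would leave instances of size about $T$ and give no lower bound.

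The first step reduces the number of claims to $T^{1+o(1)}$. We rearrange the computation so that each memory record is written once and read at most once. The read requests can then be routed from their times to their addresses through a hypercube, without collisions, and the route of a request depends only on earlier requests. The result is a system of polylogarithmically many Horn rules on $\{0,1\}^L$, where $L=\log T+O(\log\log T)$ and each rule changes at most one bit. We call the evaluation of such a system \emph{Cube Derivability (CD)}. Simulating a RAM by a cyclic circuit of quasi-linear size, using single-use memory and a self-routing network, is due to Heath, Kolesnikov and Ostrovsky~\cite{HKO23}; see also~\cite{Hea23}. We give a self-contained version that has the succinct one-bit rules we need.

The second step stores a point $z=(x,y)$ of the cube in the \emph{two ends} of a balanced path, so that each end holds only $L/2$ bits. Changing a bit is then easy. The obstacle is conjunction. It asks for the intersection of two binary relations, and concatenating paths gives only their composition. But a composition through an intermediate vertex acts as an intersection if that vertex is forced to be the midpoint of the two ends, because each half then determines the whole pair. We force the midpoint by checking three Euclidean distances. This idea goes back to Behrend~\cite{Beh46}, and it underlies the fact that an $n\times n$ matrix product contains $n^{2-o(1)}$ independent multiplications~\cite{RS78,CW90}. Here the stack performs the distance checks one coordinate at a time. The construction needs no additional vertices when it is nested, so it can be used recursively to any depth.

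\begin{figure}[t]
\centering
\begin{tikzpicture}[>=stealth]
\node (ram) at (0,0) {RAM};
\node (sum) at (4.6,0) {Single-use machine};
\node (cd) at (10.4,0) {\textbf{Cube Derivability}};
\node (gr) at (5.2,-1.5) {Grammar acting on vectors};
\node (sim) at (11,-1.5) {Simulation, tree automata};
\node (ids) at (1,-3) {\textbf{Iterated Dyck Selection}};
\node (pda) at (9,-3) {$k$-head 2NPDA, grammar and $k$ DFAs};
\draw[->] (ram) -- node[above] {\footnotesize Lemma~\ref{lem:ram}} (sum);
\draw[->] (sum) -- node[above] {\footnotesize Lemma~\ref{lem:route}} (cd);
\draw[->] (cd) -- node[left=4mm] {\footnotesize Lemma~\ref{lem:grammar}} (gr);
\draw[->] (cd) -- (sim);
\draw[->] (gr) -- node[left=4mm] {\footnotesize Lemma~\ref{lem:ids}} (ids);
\draw[->] (gr) -- (pda);
\end{tikzpicture}
\caption{The chain of reductions.}\label{fig:red}
\end{figure}

Figure~\ref{fig:red} shows the reductions. Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:cd} proves the lower bound for CD, and Section~\ref{sec:ids} transfers it to IDS. Sections~\ref{sec:pda} and~\ref{sec:tight} prove Theorems~\ref{thm:pda} and~\ref{thm:tight}. The longer verifications are in Appendix~\ref{app}.

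\section{Preliminaries}\label{sec:prelim}

Let $[i,j]=\{i,\dots,j\}$, and let $\log$ denote the binary logarithm. For a string $z$, we write $z[i]$ for its $i$-th symbol, $z[i..j]$ for a substring, and $z[i:=b]$ for $z$ with its $i$-th symbol replaced by $b$. We identify bit strings with integers, most significant bit first, and $\bin_\ell(x)$ is the $\ell$-bit representation of $x$. The Euclidean norm is $\|\cdot\|$.

Let $\Gamma$ be a set of two opening parentheses and $\overline\Gamma$ the set of the corresponding closing ones. We read a string over $\Gamma\cup\overline\Gamma$ as a sequence of stack operations: $a$ pushes $a$, and $\overline a$ pops $a$, failing unless $a$ is on top. A string is \emph{balanced} if it takes the empty stack to the empty stack without failing. For $u\in\Gamma^*$, let $\overline u$ be the string of closing parentheses that pops $u$.

\begin{definition}
\begin{itemize}
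\item \textbf{Iterated Dyck Selection (IDS).} Given strings $u,v$ and a finite set $S$ of strings over $\Gamma\cup\overline\Gamma$, decide whether $uS^*v$ contains a balanced string. The input size is $N=|u|+|v|+\sum_{s\in S}(|s|+1)$.
\item \textbf{Dyck reachability.} Given a directed graph with edge labels in $\Gamma\cup\overline\Gamma$ and two vertices, decide whether some walk from the first vertex to the second spells a balanced string.
\end{itemize}
\end{definition}

A \emph{word RAM} with word size $w$ has finitely many $w$-bit registers and $2^w$ memory cells of $w$ bits. A \emph{program} consists of loads, stores, conditional jumps, halting instructions, and the usual arithmetic, shift and bitwise operations. An algorithm uses words of $O(\log N)$ bits on inputs of size $N$. Simulating a smaller word size, or any further instruction that is computable in $\poly(w)$ time, costs a factor $\poly(w)$. Such factors do not affect our results.

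A \emph{$k$-head 2NPDA} has a finite nondeterministic control, one stack, and $k$ read-only heads that move in both directions on an input with endmarkers. It accepts if it can reach an accepting state. A \emph{2DPDA} has a deterministic control. The following is the only external result used in our lower bound proofs.

\begin{cook}[\cite{Coo72}]
The language of any $k$-head 2DPDA can be decided in $O(N^k)$ time on a word RAM.
\end{cook}

\section{RAM to Cube Derivability}\label{sec:cd}

We define two intermediate objects in Section~\ref{sec:defs} and then reduce RAM computations to each in turn.

\subsection{Cube Derivability and Single-Use Machines}\label{sec:defs}

\begin{definition}
A \emph{Horn program of dimension $L$} is a finite set of rules over \emph{predicates} $P,Q,R,\dots$. The rules derive \emph{facts} $P(z)$ with $z\in\{0,1\}^L$, and are of three kinds.
\begin{itemize}
\item An \emph{axiom} $P\leftarrow\top$ derives $P(z)$ for every $z$.
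\item A \emph{conjunction} $P\leftarrow Q\wedge R$ derives $P(z)$ from $Q(z)$ and $R(z)$.
\item A \emph{move} $P\leftarrow[i\colon a\to b]\,Q$, where $i\in[1,L]$ and $a,b\in\{0,1\}$, derives $P(z)$ from $Q(z[i:=b])$, provided that $z[i]=a$.
\end{itemize}
\textbf{Cube Derivability (CD)} asks whether a given Horn program has a finite derivation of a given fact $P_*(z_*)$. We write $M$ for $L$ plus the number of rules. An algorithm for CD may use words of $O(L+\log M)$ bits.
\end{definition}

\begin{definition}
A \emph{single-use machine} consists of integers $\sigma\ge L\ge3$, an initial \emph{record} $s_0\in\{0,1\}^\sigma$, and a Boolean circuit $F\colon\{0,1\}^\sigma\times\{0,1\}^\sigma\to\{0,1\}^\sigma$. Put $n=2^{L-2}$. The \emph{address} $\ad(s)\in[0,2n-1]$ of a record $s$ is given by its first $L-1$ bits. The run of the machine is defined by
\[
a_t=\ad(s_t),\qquad s_{t+1}=F(s_t,s_{a_t})\ \text{ for } t\in[0,n-2],\qquad s_z=0^\sigma\ \text{ for } z\in[n,2n-1].
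\]
We require that $a_0,\dots,a_{n-1}$ are pairwise distinct, and that each satisfies $a_t\le t$ or $a_t\ge n$. The machine \emph{accepts} if the last bit of $s_{n-1}$ is $1$.
\end{definition}

\subsection{RAM to Single-Use Machines}

\begin{lemma}\label{lem:ram}
Given a program $p$ and integers $K,w\ge2$, we can construct in $\poly(|p|+K+w)$ time a single-use machine with $K\le L\le K+O(\log w)$ that accepts if and only if $p$, started with word size $w$ on all-zero memory, accepts within $2^K$ steps.
\end{lemma}

\begin{proof}
Take the least $L$ with $n=2^{L-2}>(w+1)2^K$. We keep the memory of $p$ in a binary trie of depth $w$ and update it by path copying. A \emph{pointer} is the index of a record, where $0$ means nil. Besides its address, the record $s_t$ contains:
\begin{itemize}
\item the number $t$, the registers and program counter of $p$, the number of instructions simulated so far, the current depth in the trie, and an acceptance bit;
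\item a trie node, which is either a pair of pointers or a word.
\end{itemize}
A nil pointer stands for a subtree in which all words are zero. Whenever the address of a record $s_t$ would be nil, we set it to $n+t$ instead. The machine then reads the all-zero record, which represents the root of such a subtree. Initially the root pointer is nil.

We treat each instruction as an access to one cell $e\in\{0,1\}^w$. Instructions other than loads and stores access cell $0$ and ignore its content. Suppose that an instruction starts at time $t$, with $s_t$ addressing the root. For $h=0,\dots,w$, step $t+h$ reads the node of depth $h$ on the path to $e$. It copies this node into $s_{t+h+1}$ with the following changes.
\begin{itemize}
\item If $h<w$, the pointer for the bit $e[h+1]$ is redirected to $t+h+2$. Its old value becomes the address of $s_{t+h+1}$.
\item If $h=w$, the instruction is executed on the registers and on the word in the leaf. The address of $s_{t+w+1}$ is the new root $t+1$.
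\end{itemize}
After $p$ halts or $2^K$ instructions have been simulated, the machine keeps its acceptance bit and uses only nil addresses.

At the start of each instruction, the records reachable from the root already exist, have never been read, and form a trie that represents the memory. This invariant is preserved, because an instruction reads only the nodes on one path and replaces all of them by new records. Hence the addresses below $n$ are distinct and satisfy $a_t\le t$. The addresses $n+t$ are distinct as well. Finally, records have polynomial length, and the step just described is computed by a circuit that can be built in polynomial time.
\end{proof}

\subsection{Single-Use Machines to Cube Derivability}

It is convenient to write Horn programs in a higher-level notation. A \emph{table system} of dimension $L$ has finitely many \emph{tables} $X$. It derives \emph{statements} $X(z)=v$, where $z\in\{0,1\}^L$ and $v$ is a nonempty bit string whose length depends only on $X$. A \emph{clause} consists of a table $X$, a possibly empty list of premises $(Y_1,\pi_1),\dots,(Y_k,\pi_k)$, and a Boolean circuit $H$. Each $Y_j$ is a table, and each $\pi_j$ is one of the maps
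\[
z\mapsto z,\qquad z\mapsto z[i:=b],\qquad z\mapsto (z-1)\bmod 2^L,\qquad z\mapsto\lfloor z/2\rfloor .
\]
The clause derives $X(z)=v$ from the statements $Y_j(\pi_j(z))=v_j$, $j\in[1,k]$, whenever $H(z,v_1,\dots,v_k)=(1,v)$. We call the first output bit of $H$ its \emph{guard}. The system is \emph{single-valued} if it derives at most one value for each $X(z)$.

\begin{lemma}\label{lem:compile}
Given a single-valued table system, we can construct in polynomial time a Horn program of the same dimension with predicates $X_{i,b}$ such that $X_{i,b}(z)$ is derivable if and only if $X(z)=v$ is derivable for some $v$ with $v[i]=b$.
\end{lemma}

The proof uses two predicates for every wire of every circuit; see Appendix~\ref{app:compile}.

\begin{lemma}\label{lem:route}
Given a single-use machine with parameter $L$, we can construct in polynomial time a CD instance of dimension $L$ that is a yes-instance if and only if the machine accepts.
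\end{lemma}

\begin{proof}
We first assign to each time $t\in[0,n-1]$ a route through the cube. For $\ell\in[0,L-1]$, let
\[
\rho_\ell(t)=\bigl|\{t'<t : a_{t'}[1..\ell]=a_t[1..\ell]\}\bigr|,\qquad p_\ell(t)=a_t[1..\ell]\,\bin_{L-\ell}(\rho_\ell(t)).
\]
The addresses are distinct strings of $L-1$ bits, so $\rho_\ell(t)<2^{L-1-\ell}$. In particular, bit $\ell+1$ of $p_\ell(t)$ is $0$. Note that $p_0(t)=t$ and $p_{L-1}(t)=2a_t$.

For $\ell\in[0,L-2]$, the route goes from $p_\ell(t)$ to $p_{\ell+1}(t)$ by overwriting the bits with indices
\[
(i_{\ell,1},\dots,i_{\ell,L-\ell})=(\ell+1,\ L,\ L-1,\ \dots,\ \ell+2),
\]
in this order, with the corresponding bits of $p_{\ell+1}(t)$. Let $p_{\ell,h}(t)$ be the point reached after $h$ overwrites. Thus $p_{\ell,0}=p_\ell$ and $p_{\ell,L-\ell}=p_{\ell+1}$. As in the usual packing argument for butterfly networks, routes never collide.

\begin{claim}\label{clm:inj}
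Every map $p_{\ell,h}$ is injective.
\end{claim}

\begin{proof}
For $h=0$, the times with a given address prefix have distinct values of $\rho_\ell$. Let $h\ge1$. The point $p_{\ell,h}(t)$ determines $a_t[1..\ell+1]$, $\lfloor\rho_\ell(t)/2^{h-1}\rfloor$ and $\rho_{\ell+1}(t)\bmod 2^{h-1}$. Suppose that $t<t'$ agree on all three, and let $\delta=\rho_{\ell+1}(t')-\rho_{\ell+1}(t)$. Then $\delta$ counts the times in $[t,t'-1]$ whose address starts with $a_t[1..\ell+1]$. Therefore
\[
1\le\delta\le\rho_\ell(t')-\rho_\ell(t)<2^{h-1}.
\]
But $2^{h-1}$ divides $\delta$, a contradiction.
\end{proof}

We now build a table system that sends each request along its route and returns the record along the same route. The \emph{intended statements} are $\Rec(z)=s_z$ for $z\in[0,2n-1]$, and the following for each $t\in[0,n-1]$:
\begin{align*}
\Adr_\ell(p_\ell(t))&=a_t, & \Req_{\ell,h}(p_{\ell,h}(t))&=(a_t,\,p_{\ell+1}(t)),\\
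\Cnt_\ell(p_\ell(t))&=(c_0,c_1), & \Ans_{\ell,h}(p_{\ell,h}(t))&=s_{a_t}.
\end{align*}
Here $c_d$ is the number of times $t'<t$ whose address starts with $a_t[1..\ell]\,d$, stored in $L$ bits. The indices range over $\ell\in[0,L-2]$ and $h\in[0,L-\ell]$, and there is also a table $\Adr_{L-1}$. For $\ell\le L-3$, the names $\Ans_{\ell,L-\ell}$ and $\Ans_{\ell+1,0}$ denote the same table. By Claim~\ref{clm:inj}, each table has at most one intended value at each point.

The clauses are as follows. In (7) and (10), $h\ge1$, $i=i_{\ell,h}$, and there is one clause for each $b\in\{0,1\}$.
\begin{enumerate}
\item[(1)] $\Rec(0)=s_0$, and $\Rec(z)=0^\sigma$ if $n\le z<2n$.
\item[(2)] If $0<z<n$, $\Rec(z-1)=s$ and $\Ans_{0,0}(z-1)=s'$, then $\Rec(z)=F(s,s')$.
\item[(3)] If $z<n$ and $\Rec(z)=s$, then $\Adr_0(z)=\ad(s)$.
\item[(4)] If $\Adr_\ell(z)=a$ and the last $L-\ell$ bits of $z$ are all $0$, then $\Cnt_\ell(z)=(0,0)$.
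\item[(5)] If $\Adr_\ell(z)=a$, the last $L-\ell$ bits of $z$ are not all $0$, $\Adr_\ell(z-1)=a'$ and $\Cnt_\ell(z-1)=(c_0,c_1)$, then $\Cnt_\ell(z)$ is $(c_0,c_1)$ with $c_{a'[\ell+1]}$ increased by $1$.
\item[(6)] If $\Adr_\ell(z)=a$ and $\Cnt_\ell(z)=(c_0,c_1)$, then $\Req_{\ell,0}(z)=\bigl(a,\ a[1..\ell+1]\,\bin_{L-\ell-1}(c_{a[\ell+1]})\bigr)$.
\item[(7)] If $\Req_{\ell,h-1}(z[i:=b])=(a,q)$ and $z[i]=q[i]$, then $\Req_{\ell,h}(z)=(a,q)$.
\item[(8)] If $\Req_{\ell,L-\ell}(z)=(a,q)$, then $\Adr_{\ell+1}(z)=a$.
\item[(9)] If $\Adr_{L-1}(z)=a$ and $\Rec(\lfloor z/2\rfloor)=s$, then $\Ans_{L-2,2}(z)=s$.
\item[(10)] If $\Req_{\ell,h-1}(z)=(a,q)$, $q[i]=b$ and $\Ans_{\ell,h}(z[i:=b])=s$, then $\Ans_{\ell,h-1}(z)=s$.
\end{enumerate}
There are $O(L^2)$ clauses, each with a circuit of polynomial size. Appendix~\ref{app:route} shows that the derivable statements are exactly the intended ones. So the system is single-valued, and Lemma~\ref{lem:compile} yields a Horn program in which $\Rec_{\sigma,1}(n-1)$ is derivable if and only if the machine accepts.
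\end{proof}

The next corollary follows by the diagonal argument of the time hierarchy theorem for RAMs~\cite{CR73}.

\begin{corollary}\label{cor:cd}
No algorithm solves CD in $2^{L-\sqrt L}\poly(M)$ time. Consequently, if $c\ge2$ is a constant and CD reduces to a problem in time $2^{L/c+O(\sqrt L)}\poly(M)$, then that problem cannot be solved in $O(N^{c-\varepsilon})$ time for any $\varepsilon>0$.
\end{corollary}

\begin{proof}
Suppose that such an algorithm $\mathcal A$ exists, with words of at most $\kappa(L+\log M)$ bits for an integer $\kappa\ge1$. Define a program $\mathcal D$ that does the following on input $x=(p,1^K)$, where $p$ is a program text.
\begin{enumerate}
\item It forms the program $p_x$ that writes $x$ into memory, clears its registers, and then runs $p$.
\item It applies Lemmas~\ref{lem:ram} and~\ref{lem:route} to $p_x$, $K$ and $w=3\kappa K$.
\item It runs $\mathcal A$ on the resulting CD instance and gives the opposite answer.
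\end{enumerate}
Let $p$ be the text of $\mathcal D$, and let $K$ be large. Then $K\le L\le K+O(\log K)$ and $M=\poly(K)$. Hence $\mathcal A$ needs words of at most $2\kappa K$ bits, and $\mathcal D$ works correctly with word size $w$. It halts on $x$ within $2^{K-\sqrt K}\poly(K)$ steps, so $p_x$ halts within $2^K$ steps and gives the same answer. By construction, however, $\mathcal D$ accepts $x$ exactly when $p_x$ does not accept within $2^K$ steps. This is a contradiction.

For the second statement, we may assume $\varepsilon\le1$. The reduction produces instances of size at most $2^{L/c+O(\sqrt L)}\poly(M)$. An $O(N^{c-\varepsilon})$-time algorithm would thus solve CD in $2^{(1-\varepsilon/c)L+O(\sqrt L)}\poly(M)$ time.
\end{proof}

\section{Cube Derivability to Iterated Dyck Selection}\label{sec:ids}

In this section we prove Theorem~\ref{thm:ids}. Fix a CD instance, and put
\[
D=\bigl\lceil\sqrt{L/2}\,\bigr\rceil,\qquad B=2^D,\qquad U=[0,B-1]^D,\qquad V=[0,2B-1]^D.
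\]
Then $|V|=2^{D^2+D}=2^{L/2+O(\sqrt L)}$. By adding coordinates that no rule mentions, we may assume that the cube has dimension $2D^2$. We cut each point into $2D$ digits of $D$ bits, and so identify it with a pair $(x,y)\in U\times U$. The goal fact becomes $P_*(x_*,y_*)$.

\subsection{Cube Derivability to Grammars}

Our grammars have the terminal letters $\langle j,\alpha,\alpha'\rangle$, where $j\in[1,D]$ and $\alpha,\alpha'\in[0,2B-1]$. Such a letter acts as a partial map on $V$: it is defined on the vectors $x$ with $x_j=\alpha$, and it changes $x_j$ to $\alpha'$. A string acts by applying its letters from left to right. For a nonterminal $A$, let $\sem A$ be the set of pairs $(x,y)\in V\times V$ such that some string generated by $A$ maps $x$ to $y$. Concatenation in a production thus corresponds to composition of relations.

\begin{lemma}\label{lem:grammar}
In $2^{O(\sqrt L)}\poly(M)$ time we can construct a context-free grammar that has a nonterminal for each predicate $P$, with
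\[
\sem P=\{(x,y)\in U\times U : P(x,y)\text{ is derivable}\}.
\]
\end{lemma}

\begin{proof}
We translate the rules one by one.

\emph{Axioms.} For $P\leftarrow\top$, we add $P\to E_1\cdots E_D$, where $E_j\to\langle j,\alpha,\alpha'\rangle$ for all $\alpha,\alpha'<B$.

\emph{Moves.} Consider $P\leftarrow[i\colon a\to b]\,Q$, and let bit $i$ lie in the digit $x_j$ or $y_j$. For each $\alpha<B$ in which this bit equals $a$, let $\alpha'$ be $\alpha$ with the bit set to $b$. We add $P\to\langle j,\alpha,\alpha'\rangle\,Q$ if the digit is $x_j$, and $P\to Q\,\langle j,\alpha',\alpha\rangle$ if it is $y_j$.

\emph{Conjunctions.} We use a gadget that measures the distance between the two ends while transforming them. Let $A$ be a nonterminal and $\varphi$ a partial map from $[0,2B-1]^2$ to itself. For $j\in[0,D]$ and $r\in[0,DB^2]$, introduce nonterminals $A^\varphi_{j,r}$ with the productions
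\[
A^\varphi_{0,0}\to A,\qquad
A^\varphi_{j,r}\to\langle j,\alpha,\alpha'\rangle\;A^\varphi_{j-1,\,r-(\alpha-\gamma)^2}\;\langle j,\gamma',\gamma\rangle ,
\]
the latter whenever $j\ge1$, $\varphi(\alpha,\gamma)=(\alpha',\gamma')$ and $r\ge(\alpha-\gamma)^2$. Let $\varphi$ act on a pair of vectors coordinate by coordinate. Then
\begin{equation}\label{eq:wrap}
(x,y)\in\sem{A^\varphi_{D,r}}\iff \|x-y\|^2=r,\ \ \varphi(x,y)\text{ is defined, and }\varphi(x,y)\in\sem A .
\end{equation}
We need three partial maps, each defined only on the arguments shown, for $\alpha,\gamma\in[0,B-1]$:
\[
\varphi_0(\alpha,\gamma)=(2\alpha,2\gamma),\qquad
\varphi_1(2\alpha,\alpha+\gamma)=(\alpha,\gamma),\qquad
\varphi_2(\alpha+\gamma,2\gamma)=(\alpha,\gamma).
\]
For a rule $P\leftarrow Q\wedge R$ and each $r\in[0,DB^2]$, we introduce a fresh nonterminal $J_r$ and add
\[
P\to (J_r)^{\varphi_0}_{D,r},\qquad J_r\to Q^{\varphi_1}_{D,r}\;R^{\varphi_2}_{D,r}.
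\]
These productions look for a vector $m$ at squared distance $r=\|x-y\|^2$ from both $2x$ and $2y$. The only such vector is the midpoint $x+y$, and then $Q$ and $R$ are both tested on $(x,y)$. Appendix~\ref{app:grammar} proves \eqref{eq:wrap} and verifies the translation. Each rule contributes $\poly(D,B)=2^{O(\sqrt L)}$ productions, each of length at most $D+2$.
\end{proof}

\subsection{Grammars to IDS}

\begin{lemma}\label{lem:ids}
There is a constant $C_0$ such that CD reduces to IDS in time $2^{L/2+C_0\sqrt L}\poly(M)$.
\end{lemma}

\begin{proof}
Take the grammar of Lemma~\ref{lem:grammar}. Encode its symbols and the vectors of $V$ by distinct strings over $\Gamma$ of a common length $O(L+\log M)$, and identify each object with its code. Let $u=P_*\,x_*$ and $v=\overline{y_*}$. Let $S$ consist of the strings
\begin{align*}
&\overline x\ \overline A\ X_k\cdots X_1\ x &&\text{for each production } A\to X_1\cdots X_k \text{ and each } x\in V,\\
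&\overline x\ \overline f\ f(x) &&\text{for each letter } f \text{ and each } x\in V \text{ on which } f \text{ is defined}.
\end{align*}
The instance can be written down in $|V|\cdot2^{O(\sqrt L)}\poly(M)$ time.

After $u$ and any sequence of strings from $S$ that does not fail, the stack holds a vector $x$ on top of a sequence $\xi$ of grammar symbols, which we read from the top down. A string of the first kind expands the first symbol of $\xi$. A string of the second kind removes a letter from the front of $\xi$ and applies it to $x$. By induction on the number of steps, the pair $(x,\xi)$ is reachable if and only if $P_*$ has a leftmost derivation of $\eta\,\xi$ for some terminal string $\eta$ that maps $x_*$ to $x$. The string $v$ empties the stack exactly when $x=y_*$ and $\xi$ is empty. Hence $uS^*v$ contains a balanced string if and only if $(x_*,y_*)\in\sem{P_*}$, that is, if and only if $P_*(x_*,y_*)$ is derivable.
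\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ids}]
Put $C=\sqrt2\,(2C_0+1)$, and suppose that IDS can be solved in $O(N^2/2^{C\sqrt{\log N}})$ time. This bound is increasing for large $N$. We may therefore evaluate it at the size bound $N_0=2^{L/2+C_0\sqrt L}\poly(M)$ from Lemma~\ref{lem:ids}, which satisfies $\log N_0\ge L/2$. Thus CD can be solved in time
\[
2^{L+2C_0\sqrt L-C\sqrt{L/2}}\poly(M)=2^{L-\sqrt L}\poly(M),
\]
including the time for the reduction. This contradicts Corollary~\ref{cor:cd} and proves (a).

For (b), note that all strings in the instance of Lemma~\ref{lem:ids} are nonempty. Take a central vertex, a path spelling $u$ into it, a cycle through it spelling each $s\in S$, and a path spelling $v$ out of it. This graph has at most $N$ edges, and its walks from the start of the first path to the end of the last one spell exactly the strings of $uS^*v$.
\end{proof}

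\section{Two-Way Pushdown Automata}\label{sec:pda}

We use the following \emph{block decomposition} here and in the next section. For a constant $k$, partition $[1,D]$ into $k$ blocks of at most $\lceil D/k\rceil$ coordinates. Let $V_i$ be the set of restrictions of vectors in $V$ to the $i$-th block. Then $|V_i|\le2^{L/(2k)+O(\sqrt L)}$, and each letter $\langle j,\alpha,\alpha'\rangle$ tests and changes only the block that contains $j$.

\begin{proof}[Proof of Theorem~\ref{thm:pda}]
For (a), write an IDS instance as $u\,\$\,s_1\#\cdots s_k\#\,\$\,v$. A one-head 2NPDA first applies $u$ to its stack. It then, any number of times, moves its head to the beginning of some $s_i$ and applies $s_i$. Finally it applies $v$. It accepts if no pop has failed and the stack is empty. If a one-head 2DPDA accepted the same language, Cook's Theorem would give a linear-time algorithm for IDS, contradicting Theorem~\ref{thm:ids}.

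For (b), consider the following problem. The input is a string $u\in\Gamma^*$ and $k$ directed graphs whose edges are labeled by strings over $\Gamma\cup\overline\Gamma$. Each graph has a start vertex and a target vertex. Initially the stack holds $u$, and a token lies on each start vertex. A step moves one token along an edge and applies the label to the stack. The question is whether all tokens can be brought to their targets with the stack empty.

List each graph by giving, for every vertex, an entry with its binary name, its start and target marks, and the labels and endpoint names of its outgoing edges. A $k$-head 2NPDA solves the problem by keeping head $i$ in the entry of the $i$-th token. To move the token, it chooses an edge in that entry and applies the label. It then pushes a separator and the name of the endpoint, moves head $i$ to an arbitrary entry of the same graph, and verifies the name of this entry while popping back through the separator.

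To reduce CD to this problem, take the grammar of Lemma~\ref{lem:grammar} and encode its symbols over $\Gamma$ as before. Let $u=P_*$. The $i$-th graph has vertex set $V_i$, and its start and target are the restrictions of $x_*$ and $y_*$. For each letter $f$ of the $i$-th block, it has an edge labeled $\overline f$ from $x$ to $f(x)$ wherever $f$ is defined. In the first graph, every vertex also has a loop labeled $\overline A\,X_\ell\cdots X_1$ for each production $A\to X_1\cdots X_\ell$. The tokens together represent a vector of $V$, so correctness follows as in Lemma~\ref{lem:ids}. The reduction takes $2^{L/(2k)+O(\sqrt L)}\poly(M)$ time.

By Corollary~\ref{cor:cd}, the language of this 2NPDA cannot be decided in $O(N^{2k-\varepsilon})$ time. By Cook's Theorem, no 2DPDA with $2k-1$ heads accepts it.
\end{proof}

\section{Cube Derivability to Simulation and Intersection}\label{sec:tight}

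The size of an automaton is its number of states plus its number of transitions, and the alphabet is part of the input. In the \emph{simulation game} on automata $\mathcal A$ and $\mathcal B$, play begins at the initial states. In each round, Spoiler takes a transition of $\mathcal A$, and Duplicator answers with a transition of $\mathcal B$ on the same letter. Spoiler wins if Duplicator cannot answer. We say that $\mathcal B$ \emph{simulates} $\mathcal A$ if Spoiler has no winning strategy. Accepting states play no role, since all states may be taken to be accepting.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
In each case we give a reduction from CD and apply Corollary~\ref{cor:cd}, with $c=2$, $c=k$ and $c=2k$ for (a), (b) and (c), respectively.

(a) Split each point of the cube into halves $(x,y)$ of at most $\lceil L/2\rceil$ bits. The automaton $\mathcal A$ has the states $(P,x)$, and $\mathcal B$ has the states $(P,y)$ and a sink with a loop on every letter. The initial states are given by the goal fact. Each rule $\rho$ with left-hand side $P$ is a letter, with the following transitions from $(P,x)$ and $(P,y)$.
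\begin{itemize}
\item If $\rho$ is an axiom, $\mathcal A$ has a loop and $\mathcal B$ has no transition.
\item If $\rho$ is a move to $Q$, both automata change $P$ to $Q$, and the one that holds the bit tests and overwrites it. If the test fails in $\mathcal A$, there is no transition. If it fails in $\mathcal B$, the transition leads to the sink.
\item If $\rho$ is $P\leftarrow Q_1\wedge Q_2$, we add new states and two new letters $\rho_1,\rho_2$. For $e\in\{1,2\}$, the transitions are
\begin{align*}
\text{in }\mathcal A\colon\quad&(P,x)\xrightarrow{\rho}(\rho,x)\xrightarrow{\rho_e}(Q_e,x),\\
\text{in }\mathcal B\colon\quad&(P,y)\xrightarrow{\rho}(\rho,e,y)\xrightarrow{\rho_e}(Q_e,y),\qquad(\rho,e,y)\xrightarrow{\rho_{3-e}}\text{sink}.
\end{align*}
\end{itemize}
Spoiler cannot win once $\mathcal B$ is in the sink. So a winning Spoiler uses only moves whose tests succeed, and at a conjunction follows the premise chosen by Duplicator. Duplicator is stuck exactly at axioms. A winning strategy from $((P,x),(P,y))$ is therefore the same thing as a finite derivation of $P(x,y)$. Both automata have size $O(M2^{L/2})$.

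(b) Use the rules as a ranked alphabet, where axioms, moves and conjunctions have arities $0$, $1$ and $2$. Split the $L$ coordinates into $k$ parts of size at most $\lceil L/k\rceil$. A state of the $i$-th automaton is a predicate together with the bits of the $i$-th part, and its initial state is given by the goal fact. In a state with predicate $P$, it has transitions only for rules with left-hand side $P$. It accepts at an axiom, and otherwise passes the predicates of the right-hand side to the children, along with its bits. At a move whose bit lies in the $i$-th part, it also tests and overwrites that bit. These automata are deterministic and have size $O(M2^{L/k})$. The trees accepted by all of them are exactly the derivations of the goal fact.

(c) Take the grammar of Lemma~\ref{lem:grammar} with start symbol $P_*$, and use the block decomposition. The $i$-th DFA has the states $V_i$ and a rejecting sink. It applies the letters of its own block, going to the sink if the letter is undefined, and ignores all other letters. It starts in the restriction of $x_*$ and accepts in the restriction of $y_*$. A string is accepted by all $k$ DFAs if and only if it maps $x_*$ to $y_*$. The construction takes $2^{L/(2k)+O(\sqrt L)}\poly(M)$ time.
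\end{proof}

\appendix
\section{Detailed Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:compile}}\label{app:compile}

We first implement the maps that occur in premises. Each such map $\pi$ can be computed by rewriting the $L$ bits one at a time, in a fixed order, while remembering a single bit. For $z-1$, go from bit $L$ to bit $1$ and remember the borrow. For $\lfloor z/2\rfloor$, go from bit $1$ to bit $L$ and remember the previous bit. The other maps need no memory.

For a predicate $Q$, introduce predicates $Q^\pi_{h,e}$ for $h\in[0,L-1]$ and $e\in\{0,1\}$, and let $Q^\pi_{L,e}$ be $Q$ itself. Suppose that step $h+1$, with memory $e$, reads $a$ at index $i$, writes $b$, and leaves memory $e'$. Then we add the move
\[
Q^\pi_{h,e}\leftarrow[i\colon a\to b]\,Q^\pi_{h+1,e'} .
\]
Let $Q^\pi=Q^\pi_{0,e_0}$, where $e_0$ is the initial memory. The derivations of $Q^\pi(z)$ are exactly the derivations of $Q(\pi(z))$ followed by $L$ moves.

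Now consider a clause with table $X$, premises $(Y_j,\pi_j)$ and circuit $H$. We may assume that every gate of $H$ has two inputs, computing constants from $z[1]$. We may also assume that the guard has a path from some input bit of every premise, by conjoining it with $y\vee\neg y$ for such a bit $y$. For each wire $g$ and bit $b$, we define a predicate $g_b$.
\begin{itemize}
\item If $g$ carries $z[i]$, add $g_b\leftarrow[i\colon b\to b]\,T$, where $T\leftarrow\top$ is an axiom.
\item If $g$ carries bit $i$ of the $j$-th premise, let $g_b$ be $((Y_j)_{i,b})^{\pi_j}$.
\item If $g$ is the output of a gate $\psi$ with inputs $g'$ and $g''$, add $g_{\psi(b',b'')}\leftarrow g'_{b'}\wedge g''_{b''}$ for all bits $b',b''$.
\end{itemize}
Finally, if $e$ is the guard wire and $o$ carries bit $i$ of the output value, add $X_{i,b}\leftarrow e_1\wedge o_b$ for both values of $b$. The construction takes polynomial time.

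Suppose that the table system derives $X(z)=v$. By induction on this derivation, the Horn program derives the facts for all bits of its premises. It then derives $g_b(z)$ for the actual value $b$ of every wire $g$, and hence $X_{i,v[i]}(z)$ for all $i$.

Conversely, suppose that $X_{i,b}(z)$ is derived from $e_1(z)$ and $o_b(z)$. We use induction on the height of this derivation. For each premise $j$, the derivation of $e_1(z)$ contains a fact about some bit of $Y_j(\pi_j(z))$. By the induction hypothesis, the table system derives a value $v_j$ for $Y_j(\pi_j(z))$. This value is unique, because the system is single-valued. So every fact about $Y_j(\pi_j(z))$ that is used below $e_1(z)$ or $o_b(z)$ states a correct bit of $v_j$. The wire facts in this evaluation of $H$ therefore state the actual wire values on the input $(z,v_1,\dots,v_k)$. Thus the guard is $1$ and bit $i$ of the output value is $b$, as required. \qed

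\subsection{Proof of Lemma~\ref{lem:route}}\label{app:route}

\begin{claim}
Every derivable statement is intended.
\end{claim}

\begin{proof}
We check that each clause takes intended premises to an intended conclusion. By Claim~\ref{clm:inj}, an intended statement of a table other than $\Rec$ belongs to a unique time $t$, determined by its point.

Clause (1) holds by the definition of the run. Clauses (2) and (3) hold because $p_0(t)=t$.

In (4) and (5), the premise $\Adr_\ell(z)=a$ gives $z=p_\ell(t)$ for some $t$. In (4) we have $\rho_\ell(t)=0$, so both counters are $0$. In (5) we have $\rho_\ell(t)\ge1$. Then $z-1=p_\ell(t^-)$, where $t^-$ is the last time before $t$ with the same address prefix of length $\ell$. The counters of $t$ differ from those of $t^-$ only in that they also count $t^-$.

In (6) we have $c_{a[\ell+1]}=\rho_{\ell+1}(t)$, so the second component is $p_{\ell+1}(t)$.

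In (7), the premise gives $z[i:=b]=p_{\ell,h-1}(t)$ and $q=p_{\ell+1}(t)$. Since $z[i]=q[i]$, we get $z=p_{\ell,h}(t)$. Clause (8) holds because $p_{\ell,L-\ell}=p_{\ell+1}$.

In (9) we have $z=p_{L-1}(t)=2a_t$, so $s=s_{a_t}$. This point also equals $p_{L-2,2}(t)$.

In (10), the first premise gives $z=p_{\ell,h-1}(t)$ and $q=p_{\ell+1}(t)$. Hence $z[i:=b]=p_{\ell,h}(t)$, and the intended value of $\Ans_{\ell,h}$ at this point is $s_{a_t}$.
\end{proof}

\begin{claim}
Every intended statement is derivable.
\end{claim}

\begin{proof}
Clause (1) gives $\Rec(z)$ for $z\in[n,2n-1]$. We show by induction on $t$ that $\Rec(t)=s_t$ and all other intended statements for time $t$ are derivable.

The statement $\Rec(t)=s_t$ follows from (1) if $t=0$, and otherwise from (2) and the induction hypothesis. Clause (3) then gives $\Adr_0(t)=a_t$.

For $\ell=0,\dots,L-2$ in turn, we obtain $\Cnt_\ell(p_\ell(t))$ from (4) or (5). Apart from $\Adr_\ell(p_\ell(t))$, this uses only statements for a time $t^-<t$. Clauses (6), (7) and (8) then give all the values $\Req_{\ell,h}(p_{\ell,h}(t))$ and the value $\Adr_{\ell+1}(p_{\ell+1}(t))$.

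Since $a_t\le t$ or $a_t\ge n$, the statement $\Rec(a_t)=s_{a_t}$ has already been derived. So (9) applies at the point $2a_t$. Repeated use of (10) carries $s_{a_t}$ back along the route of $t$, giving all the values $\Ans_{\ell,h}(p_{\ell,h}(t))$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:grammar}}\label{app:grammar}

We first prove \eqref{eq:wrap}, in the following stronger form. A pair $(x,y)$ lies in $\sem{A^\varphi_{j,r}}$ if and only if $\sum_{k\le j}(x_k-y_k)^2=r$ and applying $\varphi$ to the first $j$ coordinates of $(x,y)$ is defined and gives a pair in $\sem A$.

For $j=0$ this is immediate, since $A^\varphi_{0,r}$ has no production when $r>0$. For $j\ge1$, the production with parameters $\alpha,\gamma$ yields $(x,y)$ exactly when $x_j=\alpha$, $y_j=\gamma$, and
\[
\bigl(x[j:=\alpha'],\ y[j:=\gamma']\bigr)\in\sem{A^\varphi_{j-1,\,r-(\alpha-\gamma)^2}} .
\]
The statement for $j$ now follows from the statement for $j-1$. This argument is valid for an arbitrary relation in place of $\sem A$.

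Call a nonterminal \emph{auxiliary} if it is not a predicate. Every cycle of dependencies among nonterminals passes through a predicate. Hence, if we interpret each predicate $P$ as an arbitrary relation $\mathcal R_P\subseteq U\times U$, the productions determine a relation for each auxiliary nonterminal.

\begin{claim}\label{clm:step}
Under any such interpretation, the productions added for a rule with left-hand side $P$ yield exactly the pairs $(x,y)\in U\times U$ for which the rule derives $P(x,y)$ in one step from the facts in $\mathcal R$.
\end{claim}

\begin{proof}
For an axiom, $E_1\cdots E_D$ checks that each coordinate is below $B$ and replaces it by an arbitrary value below $B$. It therefore yields $U\times U$.

For a move on a bit of $x$, the productions yield $(x,y)$ exactly when that bit is $a$ and setting it to $b$ gives a pair in $\mathcal R_Q$. The same holds for a bit of $y$, since the final letter changes the digit $\alpha'$ back to $\alpha$.

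Consider a conjunction $P\leftarrow Q\wedge R$. By \eqref{eq:wrap}, its productions yield $(x,y)$ if and only if $x,y\in U$ and, for $r=\|x-y\|^2$, there is a vector $m\in V$ with
\[
\|2x-m\|^2=\|m-2y\|^2=r,\qquad\varphi_1(2x,m)\in\mathcal R_Q,\qquad\varphi_2(m,2y)\in\mathcal R_R .
\]
Here $r\le DB^2$ holds automatically. By the parallelogram law,
\[
\|2x-m\|^2+\|m-2y\|^2=2\,\|m-(x+y)\|^2+2\,\|x-y\|^2 ,
\]
so the two distance conditions force $m=x+y$. Conversely, $m=x+y$ lies in $V$ and satisfies both of them. For this vector, $\varphi_1(2x,m)=\varphi_2(m,2y)=(x,y)$. So the productions yield exactly $\mathcal R_Q\cap\mathcal R_R$.
\end{proof}

The relations $\sem P$ form the least family that is closed under the productions, and they are reached by applying the productions repeatedly, starting from the empty relations. The derivable facts are obtained from the rules in the same way. By Claim~\ref{clm:step}, the two iterations agree at every stage, which proves the lemma. \qed

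\end{document}
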